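# Serrin planar domains with three ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study smooth planar domains on which $\Delta u+2=0$ has a positive solution with $u=0$ and $|\nabla u|=1$ on the boundary. We prove that, if the boundary has finitely many components, every end converges exponentially to one of the periodic bands of Cerezo, Fernández and Mira. We then classify the simply connected immersed solutions with three such ends. They are in bijection with the product of a half-line and an open triangle, and some of them are embedded. Three prescribed bands are the asymptotes of exactly two, one or no solutions, according to an explicit criterion. In particular, every Serrin domain with at most three boundary components is a disk, a periodic band, or a member of this new family.

## 1. Introduction and presentation of the main results

### 1.1. Statement of the problem

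A *Serrin domain* is a smooth domain $\Omega\subset\mathbb R^2\equiv\mathbb C$ carrying a solution of
$$\Delta u+2=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad|\nabla u|=1\ \text{ on }\partial\Omega. \tag{1.1}$$
The bounded ones are unit disks [Se]. Periodic examples were found near a flat band in [FMW] and near a chain of disks in [DDMW]. Cerezo, Fernández and Mira [CFM] joined these regimes by a family of periodic bands $\Omega_\tau$, $\tau\in(0,1]$, with $\Omega_1$ flat. We scale these bands so that (1.1) holds. The present state of the classification is as follows.

**Theorem 1.1** (Ros–Sicbaldi [RS], Hauswirth–Mira [HM]). *Let $\Omega$ be an unbounded Serrin domain with finitely many boundary components. Each end of $\Omega$ stays at bounded distance from a line, and there are at least two ends. If there are exactly two, then $\Omega$ is congruent to some $\Omega_\tau$.*

This leaves two basic questions. The first is posed in [CFM, §11].

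**(I)** Is every end asymptotic to some $\Omega_\tau$?

**(II)** What are the solutions with more than two ends?

### 1.2. The ends of a Serrin domain

Our first result answers (I). It is the counterpart of the asymptotics theorem of Korevaar, Kusner and Solomon [KKS] for constant mean curvature (CMC) surfaces.

**Theorem 1.2.** *Every end of a Serrin domain with finitely many boundary components converges exponentially to a congruent copy of some $\Omega_\tau$, in the sense of Definition 3.5.*

### 1.3. The space of triunduloids

Our main result solves (II) for the first open topological type. As in CMC theory, the natural class consists of immersed domains.

**Definition 1.3.** A *Serrin triunduloid* is an immersion into $\mathbb C$ of a closed disk minus three boundary points, together with a solution of (1.1), such that each end converges exponentially to a band. We label the ends counterclockwise, and identify triunduloids that differ by a direct isometry preserving the labels.

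In Section 3 we attach to each band a meromorphic function $c_\tau(\lambda)=-\cos\alpha_\tau(\lambda)$, where $\alpha_\tau$ is an explicit elliptic integral. For three bands we write $c_j=c_{\tau_j}$ and
$$\Gamma=1+2c_1c_2c_3-c_1^2-c_2^2-c_3^2 .$$

**Theorem 1.4.** *Let $\mathbf T=\{t\in(0,1)^3:t_1+t_2+t_3=1\}$. There is a bijection $(s,t)\mapsto\Omega(s,t)$ from $(1,\infty)\times\mathbf T$ onto the set of Serrin triunduloids, with these properties.*

1. *The $j$-th end of $\Omega(s,t)$ is asymptotic to $\Omega_{\tau_j}$, where $\tau_j$ is the unique solution of $c_{\tau_j}(s)=\cos2\pi t_j$.*
2. *The number of triunduloids with prescribed $(\tau_1,\tau_2,\tau_3)$ is two, one or zero, according as $\max_{\lambda>1}\Gamma(\lambda)$ is positive, zero or negative.*
3. *If $t=(\frac13,\frac13,\frac13)$ and $s$ is close to $1$, then $\Omega(s,t)$ is embedded.*

**Corollary 1.5.** *The Serrin domains with at most three boundary components are the unit disk, the bands $\Omega_\tau$, and the embedded members of the family $\Omega(s,t)$.*

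Each band has a *necksize* $n(\tau)\in(0,\pi]$, defined by $\cos n(\tau)=\max_{\lambda>1}c_\tau(\lambda)$. The flat band has necksize $\pi$.

**Corollary 1.6.** *The necksizes of a triunduloid satisfy $n_1+n_2+n_3\le2\pi$, so at most one end is flat. A triunduloid with all ends asymptotic to $\Omega_\tau$ exists if and only if $n(\tau)\le 2\pi/3$.*

Theorem 1.4 is the overdetermined analogue of the classification of CMC triunduloids by Große-Brauckmann, Kusner and Sullivan [GKS]. Their proof uses conjugate minimal surfaces in $\mathbb S^3$, and we know of no substitute for these in (1.1). We work with a spectral parameter instead.

Several tools are borrowed. At $\lambda=1$, the linear equation (2.1) appears in [ABKT]. Our matrix $K$ is a boundary matrix in the sense of Sklyanin [Sk], and the integrability of Serrin's condition was exploited in [CFM, HM]. The curvature estimate in Section 4 adapts the flux argument of [HM]. Hypergeometric equations were used to build CMC trinoids in [SKKR]. Our analysis of the constructed ends follows ideas of [KRS], and of [T2] for small necks. Solving a Riemann–Hilbert problem through a vanishing lemma is classical [Z]. The main new ingredients are the zero count of Lemma 3.2, the positivity in Lemma 6.1, and the index inequality of Lemma 7.1.

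### 1.4. Structure of the paper

Section 2 associates a Hermitian form to each boundary curve, and Section 3 studies these forms for bands. Section 4 proves Theorem 1.2. Section 5 finds a necessary condition on the three ends of a triunduloid. Sections 6, 7 and 8 treat existence, uniqueness and embeddedness. Section 9 assembles the proof of Theorem 1.4, and Section 10 lists open problems.

## 2. Boundary curves and Hermitian forms

### 2.1. Basic formulas

Let $z:\Sigma\to\mathbb C$ be a simply connected immersed piece of a solution. Its free boundary is real analytic [KN]. Regard $N=-\nabla u$ as a complex number, so that $N$ is the exterior normal $\nu$ along the boundary. Then $f=\bar z-\bar N$ is holomorphic, and the Hopf differential $Q=dz\,df$ is real along the boundary. For $\lambda\in\mathbb C$ consider
$$d\psi=A\psi,\quad \psi=\binom ab,\quad A=\begin{pmatrix}0&dz\\-\lambda\,df&0\end{pmatrix},\qquad K=\begin{pmatrix}\lambda&-\lambda\nu\\-\lambda\bar\nu&1\end{pmatrix}. \tag{2.1}$$
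Let $\mathcal V(\lambda)$ be the solution space, with the determinant as volume form. Write $G^\dagger(\lambda)=G(\bar\lambda)^*$. Along a boundary curve,
$$dK+A^\dagger K+KA=\begin{pmatrix}2\lambda^2\,\mathrm{Re}(\nu\,df)&\lambda(dz-d\bar f-d\nu)\\ \lambda(d\bar z-df-d\bar\nu)&-2\lambda\,\mathrm{Re}(\bar\nu\,dz)\end{pmatrix}=0. \tag{2.2}$$
So each boundary curve defines a constant pairing $H(\tilde\psi,\psi)=\tilde\psi^*K\psi$ of $\mathcal V(\bar\lambda)$ with $\mathcal V(\lambda)$. In a unimodular frame, $H$ is an entire matrix with
$$H^\dagger=H,\qquad\det H=\lambda(1-\lambda),\qquad H>0\ \text{ on }(0,1). \tag{2.3}$$

Extend $K$ to the interior by $E=\begin{pmatrix}\lambda&-\lambda N\\-\lambda\bar N&1-2\lambda u\end{pmatrix}$. Using only $N=z-\bar f$ and $du=-\mathrm{Re}(\bar N dz)$, we get
$$dE+A^\dagger E+EA=2\lambda^2\begin{pmatrix}\mathrm{Re}(N\,df)&u\,d\bar f\\u\,df&0\end{pmatrix}. \tag{2.4}$$
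Integrate this between two boundary curves with forms $H,H'$, in a frame equal to $\begin{pmatrix}1&z\\0&1\end{pmatrix}$ at $\lambda=0$. Since $2\,\mathrm{Re}(N\,df)=-d(|N|^2+2u)$, integration by parts gives
$$H'-H=\lambda^2\begin{pmatrix}0&-F\\-\bar F&*\end{pmatrix}+O(\lambda^3),\qquad F=\int(1-4u)\,dz+N^2d\bar z. \tag{2.5}$$
We call $F$ the *flux*. Its integrand is closed and vanishes along the boundary. If $F\neq0$, the points $z_0$ for which the solution $(z-z_0,1)$ is null for the leading term of (2.5) form a line, the *axis*. For a band this is its central line, by symmetry.

Finally, put
$$M=H^{-1}H'\in SL_2,\qquad c=\tfrac12\operatorname{tr}M=1+\tfrac12|F|^2\lambda^3+O(\lambda^4).$$
If $\langle\,,\rangle$ is the bilinear form with $\langle H,H\rangle=\det H$, then $\langle H,H'\rangle=\lambda(1-\lambda)c$.

### 2.2. Large values of $\lambda$

Consider a half-strip $|\mathrm{Im}\,w|\le W/2$ on which $Q=dw^2$. Let $H$ belong to the lower side and $H'$ to the upper side. Put $v=dz/dw$, $h=-v'/2v$ and $\omega=\log|v|$. On $\mathrm{Im}\,w=\pm W/2$ we have $\nu=\pm iv/|v|$, and $d\nu=dz-d\bar f$ becomes
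$$\partial\omega/\partial\,\mathrm{Im}\,w=\pm2\sinh\omega. \tag{2.6}$$

Assume that $v^{\pm1}$ and their derivatives are bounded. Let $k=\sqrt{-\lambda}$, with $\mathrm{Re}\,k\geq0$. The substitution $a=\sqrt v\,(a_++a_-)$, $b=k(a_+-a_-)/\sqrt v$ gives
$$a_\pm'=\pm ka_\pm+ha_\mp. \tag{2.7}$$
Transport by $i\sigma$ is then $\mathrm{diag}(e^{ik\sigma},e^{-ik\sigma})+O(|k|^{-1}e^{|\sigma\,\mathrm{Im}\,k|})$. On the two sides, $K$ becomes $\pm2i\lambda k\left(\begin{pmatrix}0&1\\-1&0\end{pmatrix}+O(1/k)\right)$. Hence in this gauge, uniformly in $w$,
$$M=-\mathrm{diag}(e^{2ikW},e^{-2ikW})+O(|k|^{-1}e^{2W|\mathrm{Im}\,k|}). \tag{2.8}$$
For large $\lambda>0$, a solution growing towards the lower side makes $H+H'$ negative.

We call circles $|\lambda|=R_n\to\infty$ *good* if $2W\sqrt{R_n}$ stays away from $\pi\mathbb Z$. On them, $|\sin2kW|\asymp e^{2W|\mathrm{Im}\,k|}$. Good circles exist simultaneously for any finite set of widths.

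## 3. The angle function of a band

### 3.1. The bands

We recall [CFM, §9] in our scale. Let $\mathsf a''=2\mathsf a^3-(\tau+1/\tau)\mathsf a$, with $\mathsf a(0)=0$ and $\mathsf a'(0)=1$, so that $\sup\mathsf a=\sqrt\tau$. Let $x^*$ be the first positive zero of the even solution of $\mathfrak h''=(2\mathsf a^2-\tau-1/\tau)\mathfrak h$. Set
$$\kappa=\mathsf a(x^*)^{-2},\qquad W=x^*\mathsf a(x^*),\qquad\lambda_-=\kappa\tau,\qquad\lambda_+=\kappa/\tau.$$
Then $\Omega_\tau$ is parametrized by $|\mathrm{Im}\,w|\le W/2$, with $Q=dw^2$. The function $v=v_\tau$ is positive and periodic on $\mathbb R$, and
$$h'=\kappa(v-1/v),\qquad h^2+\kappa(v+1/v)=\lambda_-+\lambda_+. \tag{3.1}$$
For $\tau=1$ we have $v\equiv1$, $W=1$ and $\sqrt\kappa=\coth\sqrt\kappa$. For $\tau<1$ the function $v$ is elliptic and
$$\partial\omega/\partial\,\mathrm{Im}\,w=\beta(\mathrm{Im}\,w)\sinh\omega,\qquad\beta(\sigma)=2\sqrt\kappa\,\mathsf a(2\sqrt\kappa\,\sigma). \tag{3.2}$$
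Here $\beta$ is odd, increases on $[-L/2,L/2]$, and satisfies $\beta(\sigma+L)=-\beta(\sigma)$, where $2iL$ is a period of $v$.

As $\tau\to0$ we have $x^*/\sqrt\tau\to\pi/2$, so $\kappa\sim1/\tau$ and $W\sim\pi\tau/2$. The real period of $v$ divided by $W$ tends to infinity, and $\Omega_\tau$ tends to a chain of unit disks.

Sturm comparison of $\mathfrak h$ with $\mathsf a'$ gives $\mathsf a'>0$ on $[0,x^*]$. Thus $\lambda_->1$ and $W<L$.

By (3.1), the matrix
$$X=\begin{pmatrix}\lambda h&\lambda v-\kappa\\ \lambda(\kappa-\lambda/v)&-\lambda h\end{pmatrix} \tag{3.3}$$
satisfies $dX=[A,X]$ and $X^2=y^2I$, where $y^2=-\lambda(\lambda-\lambda_-)(\lambda-\lambda_+)$.

On the real axis, (2.1) is the periodic Sturm–Liouville equation $-(a'/v)'=\lambda a/v$. The eigenvectors of $X$ are its Floquet solutions, with $a=\sqrt{\lambda v-\kappa}\,\exp\int \frac{\pm yv\,dw}{\lambda v-\kappa}$. So its Lyapunov exponent $\ell(\lambda)$ vanishes on $[0,\lambda_-]\cup[\lambda_+,\infty)$, and is positive and harmonic elsewhere. On $\mathbb C\setminus[0,\infty)$, the branch $y\sim\lambda k$ corresponds to the growing solution.

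### 3.2. The angle function

The matrix $M$ is periodic in $w$, so it commutes with the Floquet matrix and hence with $X$. On $\mathbb C\setminus[0,\infty)$, write its eigenvalue on the growing solution as $-e^{i\alpha}$. By (2.8) we can normalize $\alpha=2Wk+O(1/k)$. Then $c=-\cos\alpha$. Put $\mu=\frac14(1-\alpha^2/\pi^2)$.

**Proposition 3.1.** *We have $\alpha(0)=\pi$ and $\alpha(\lambda_\pm)=0$. For some $\lambda_*\in[\lambda_-,\lambda_+]$,*
$$\alpha'(\lambda)=-\frac{Wk\,(\lambda_*-\lambda)}{(1-\lambda)\sqrt{(\lambda_--\lambda)(\lambda_+-\lambda)}}. \tag{3.4}$$
*Moreover:*

(a) *$\alpha^2$ is holomorphic on $\mathbb C\setminus[0,1]$, and $\alpha^2=-4W^2\lambda+O(1)$ at infinity.*

(b) *On the upper edge of $(0,1)$, $\alpha=\pi+id$ with $d>0$. The function $(\alpha-\pi)/k^3$ is holomorphic and non-zero at $0$, so $F\ne0$. The function $\alpha+i\log(1-\lambda)$ continues from the upper half-plane holomorphically to $1$.*

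(c) *On $(1,\infty)$ we have $0\le\alpha<\pi$ in $[\lambda_-,\lambda_+]$ and $\alpha^2<0$ elsewhere. In particular $c<1$ there.*

(d) *$\mathrm{Re}\,\alpha$ and $\mathrm{Re}\frac{\pi-\alpha}\lambda$ are positive off $[0,\infty)$, and $\mathrm{Re}(\mu/\lambda)>0$ off $[0,1]$. As $\tau\to0$, $\mu=O(\tau^2)$ locally uniformly off $[0,1]$.*

*Proof.* For $\tau=1$, direct computation gives $\alpha=\pi+2k-2\arctan k$. This satisfies (3.4) and vanishes at $\lambda=\kappa$.

For $\tau<1$, $d\alpha$ is an odd meromorphic differential on the curve of pairs $(\lambda,y)$. It has a double pole at infinity and at most simple poles over $1$. It vanishes at $0$, because $c=1+O(\lambda^3)$. This gives (3.4), with $\lambda_*$ real. The values $\alpha(0)$ and $\alpha(\lambda_\pm+i0)$ lie in $\pi\mathbb Z$ and are continuous in $\tau\in(0,1]$, so they equal their values at $\tau=1$. Then $\alpha(\lambda_-)=\alpha(\lambda_+)$ locates $\lambda_*$, and the drop of $\mathrm{Re}\,\alpha$ from $\pi$ to $0$ gives the residue at $1$.

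Now (a), (b) and (c), except for the bound $\alpha<\pi$, are read off from (3.4). On both edges of $(0,1)$ we have $\mathrm{Re}\,\mu=d^2/4\pi^2$. The minimum principle gives $\mathrm{Re}(\mu/\lambda)>0$, which completes (c). It gives the other two inequalities in the same way. Since $\mu/\lambda$ equals $W^2/\pi^2$ at infinity, Harnack's inequality gives the last claim. ∎

**Lemma 3.2.** *Let $\alpha_1,\dots,\alpha_n$ be angle functions. Let $\Pi\not\equiv0$ be a polynomial in the $\alpha_j^2$ that is a product of factors $\pi l_0+\sum_{j\geq1} l_j\alpha_j$ with integer coefficients. Put $l=\sum_{j\ge1}l_j$, and assume that no factor has $l=0\neq l_0$. Give a factor the weight $-\frac32$ if $l_0+l=0$, and $\frac12\operatorname{sign}(l(l_0+l))$ otherwise.*

*Then the number of zeros of $\Pi$ off $[0,1]$ is at most its pole order at infinity plus the sum of the weights. If equality holds, each factor with $l_0+l=0$ has order exactly $\frac32$ at $0$ and no zero on $(0,1)$.*

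*Proof.* Apply the argument principle to $\mathbb C\setminus[0,1]$. The two edges contribute equally. On the upper edge, a factor equals $\pi(l_0+l)+i\sum l_jd_j$.

If $l_0+l\ne0$, its imaginary part runs from $0$ to $l\cdot\infty$, so its argument changes by $\pi$ times its weight. A logarithmic singularity at $1$ adds nothing.

If $l_0+l=0$, the factor is purely imaginary. The half circle around $0$ then contributes at most $-3\pi/2$, and each half circle around a zero in $(0,1]$ contributes negatively. ∎

**Corollary 3.3.** *The only zeros of $\alpha^2$ are $\lambda_\pm$. For each integer $m\geq2$, $\alpha^2-m^2\pi^2$ has a single zero $\lambda_m$, which is simple and negative. For each $s>1$, the map $\tau\mapsto\alpha_\tau(s)^2$ is injective and takes every value in $[0,\pi^2)$.*

*Proof.* Lemma 3.2 allows two zeros for $\alpha^2$, one for $m^2\pi^2-\alpha^2$, and none for $\alpha_\tau^2-\alpha_{\tau'}^2$. The last function is not identically zero if $\tau\neq\tau'$, since $\lambda_-/\lambda_+=\tau^2$. On the negative axis, $\alpha$ runs from $\pi$ to $\infty$. Finally, $\alpha_\tau(s)^2\le0$ for $\tau=1$, and $\alpha_\tau(s)^2\to\pi^2$ as $\tau\to0$. ∎

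**Lemma 3.4.** *Let $H,H'$ satisfy (2.3), with $H'-H=O(\lambda^2)$ and $c=c_\tau$. Then*
$$X=\frac{iy}{\sin\alpha}(M-cI) \tag{3.5}$$
*is holomorphic except for at most simple poles at the points $\lambda_m$. It is skew for $H$ and $H'$, satisfies $X^2=y^2I$, and $X(0)$ has image in $\ker H(0)$. For a band it equals (3.3).*

*Proof.* By Corollary 3.3, $y/\sin\alpha$ is a real meromorphic function. It vanishes at $1$, and its only poles are simple ones at $0$ and the $\lambda_m$. The matrix $M$ is self-adjoint for both forms, and $M-I=\operatorname{adj}(H)(H'-H)/\lambda(1-\lambda)$. These facts give all claims but the last. For that one, compare eigenvalues on the Floquet solutions. ∎

**Definition 3.5.** An end *converges exponentially* to $\Omega_\tau$ if it is conformally a half-strip $\{\mathrm{Re}\,w\ge R,\ |\mathrm{Im}\,w|\le W/2\}$ on which $Q=dw^2$ and
$$dz/dw=e^{i\phi}v_\tau(w+w_0)+O(e^{-\epsilon\,\mathrm{Re}\,w}),\qquad \phi,w_0\in\mathbb R,\quad\epsilon>0.$$

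By integration, $z$ and $u$ then differ from the data of a congruent copy of $\Omega_\tau$ by exponentially small terms.

## 4. The ends: proof of Theorem 1.2

Let $p\in\Omega$ and $R=\operatorname{dist}(p,\partial\Omega)$. The function $u-\frac12(R^2-|z-p|^2)$ is harmonic and non-negative in $B_R(p)$. It vanishes at a contact point, with inner normal derivative $1-R$. Hence $R\le1$, and Harnack's inequality gives $|\nabla u(p)|\le4$.

Let $\mathcal E$ be an end, with sides $\gamma,\gamma'$ and flux $F$. By Theorem 1.1 we may assume that it lies in a horizontal half-strip. All limits below are pointed limits for the inner distance. A curvature bound suffices to take them. Indeed, two sheets of the boundary cannot approach each other across the domain, by the divergence theorem for $\nabla u$ in the thin region between them. Higher estimates then follow from [KN].

**Step 1: the curvature is bounded.** Otherwise, rescale by factors $1/\rho_n\to\infty$ at points of almost maximal curvature. The limit has embedded interior and a non-flat boundary without closed components. It carries a positive harmonic function with bounded gradient and the boundary values in (1.1).

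The maximum principle for the bounded holomorphic function $\bar N$ gives $|N|<1$. So the limit is strictly concave, and its boundary cannot touch itself. The boundary is disconnected, because such a domain bounded by a single proper arc is a half-plane [T].

Choose a segment in the limit joining two boundary components, with unit direction $e$. Along it,
$$\mathrm{Re}\Big(\bar e\int dz+N^2d\bar z\Big)\ge\int(1-|N|^2)\,|dz|>0 .$$
Hence $\mathcal E$ has pairs of boundary points whose flux is non-zero and of order $\rho_n$. But such a flux can only be $0$ or $\pm F$, a contradiction.

**Step 2: moving lines.** Let $\mathcal L$ be the family of limits at infinity of horizontal translates of $\mathcal E$. Its members are unbounded solutions in a fixed strip, whose boundaries might touch themselves from outside. Let $\mathcal L'\subset\mathcal L$ be non-empty and closed under horizontal translations and limits.

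Reflect all members of $\mathcal L'$ simultaneously in a descending horizontal line. Continue as long as every reflected cap lies in its domain. By compactness, at the critical height some member has an interior tangency or meets the line orthogonally. The Hopf and corner lemmas of [Se] involve only one sheet of the boundary, so they apply. That member is therefore a symmetric bigraph, and by Theorem 1.1 it is a band whose axis is the critical line.

**Step 3: every limit is the same band.** The distance from points of $\mathcal E$ to each of $\gamma,\gamma'$ is bounded. Otherwise, the limits in which all fluxes vanish would form a non-empty family $\mathcal L'$. It would contain a band, contrary to Proposition 3.1(b).

So each band in $\mathcal L$ takes one side from $\gamma$ and one from $\gamma'$. It therefore has the same axis and the same function $c$ as $\mathcal E$. Applying Step 2 to $\mathcal L$ from above and from below, we find that both critical lines are this axis. Thus all members of $\mathcal L$ are symmetric bigraphs, hence bands. By Corollary 3.3 they have the same $\tau$.

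It follows that $w=\int\sqrt Q$ identifies a subend with a half-strip of width $W$, and that translates of $v$ subconverge to real translates of $v_\tau$.

**Step 4: exponential convergence.** View (3.5) as a matrix $X(w,\lambda)$ with $dX=[A,X]$. Its residue $R_m(w)$ at $\lambda_m$ is parallel. It tends to zero along the end, because (3.3) has no poles. Hence $R_m$ is nilpotent, and is the tensor square of a solution $\psi\to0$ of (2.1).

The limit equations have no non-zero bounded solutions at $\lambda_m$. By compactness, there is $C$ with $|\psi(w)|\le\frac12\sup_{|w'-w|\le C}|\psi(w')|$ for large $w$. So $\psi$ decays exponentially. For large $m$, (2.7) shows that the rate is at least $\sqrt{|\lambda_m|}-\sup|h|$. By (2.8) on good circles, $R_m$ is polynomially bounded in $m$. Therefore $\sum|\lambda_m|\,|R_m|=O(e^{-\epsilon\,\mathrm{Re}\,w})$.

By (2.8) again, the entire function $X-\sum R_m/(\lambda-\lambda_m)$ is a polynomial of the form
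$$\begin{pmatrix}\lambda h_1+h_0&\lambda v-\kappa_1\\-\lambda^2/v+\lambda\kappa_2+r_0&-\lambda h_1-h_0\end{pmatrix}.$$
Since $X(w,0)$ is strictly upper triangular, $h_0$ and $r_0$ are exponentially small. The equation $dX=[A,X]$ gives $h_1=h$ and $h'=\kappa_2v-\kappa_1/v$, and shows that $\kappa_1',\kappa_2'$ are exponentially small. By Step 3, $\kappa_1,\kappa_2\to\kappa$. Together with $X^2=y^2I$, this shows that both equations (3.1) hold up to exponentially small errors.

The system (3.1) for $(\log v,h)$ is a holomorphic Hamiltonian system with one degree of freedom. Use action-angle coordinates near the real periodic orbit if $\tau<1$, and Birkhoff coordinates near the centre if $\tau=1$. The frequency depends only on the energy, so it is constant up to an exponentially small error. Integrating from infinity gives $v=v_\tau(w+w_0)+O(e^{-\epsilon\,\mathrm{Re}\,w})$. By Step 3, $w_0$ can be taken real. ∎

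## 5. Triples of bands

**Proposition 5.1.** *Suppose that three bands satisfy $\Gamma(\lambda)\geq0$ for some $\lambda>1$. Then*
$$\Pi=\prod(\pi\pm\alpha_1\pm\alpha_2\pm\alpha_3)$$
*has exactly two zeros $1<s_-\le s_+$ off $[0,1]$, counted with multiplicity. They are also the zeros of $\Gamma$ in $(1,\infty)$. Each of the triples $(|F_j|)$, $(W_j)$ and $(d_j(\lambda))$, $0<\lambda<1$, satisfies the strict triangle inequalities.*

*Proof.* We have $\Gamma=-4\prod\cos\frac12(\alpha_1\pm\alpha_2\pm\alpha_3)$. By Proposition 3.1(c), $\Gamma$ and $\Pi$ have the same zeros on $(1,\infty)$, with the same multiplicities. There are at least two, since $\Gamma\to-\infty$ at both ends of this interval.

Lemma 3.2 allows at most $4+\frac52-\frac92=2$ zeros, so equality holds. Thus $d_1+d_2-d_3$, which is positive near $1$, is positive on $(0,1)$ and has exact order $\frac32$ at $0$. Since $d_j\sim|F_j|\lambda^{3/2}$, this gives the inequalities for $d_j$ and $|F_j|$.

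On the negative axis, $\alpha_1+\alpha_2-\alpha_3-\pi$ has no zeros and is positive near $0$. At $-\infty$ it equals $2k(W_1+W_2-W_3)-\pi+o(1)$. Hence $W_1+W_2>W_3$. ∎

For a triunduloid, let $H_j,H_{j+1}$ be the forms of the lower and upper sides of the $j$-th end. Put $M_j=H_j^{-1}H_{j+1}$, so that $M_1M_2M_3=I$. The Gram determinant of $H_1,H_2,H_3$ is $\lambda^3(1-\lambda)^3\Gamma$.

**Proposition 5.2.** *The ends of a triunduloid satisfy $\Gamma(\lambda)\ge0$ for some $\lambda>1$.*

*Proof.* Suppose not. Then for every $\lambda>1$ the $H_j$ span a Lorentzian subspace of the Hermitian matrices. So
$$C_\lambda=\Big\{x\in\mathbb R^3:\sum x_jH_j>0\Big\}$$
is a non-empty open convex set.

Since $c_j<1$, we have $\det(xH_j-x'H_{j+1})\le0$ for $x,x'\ge0$. Hence the median of the three coordinates never vanishes on $C_\lambda$. Its sign is therefore constant on $C_\lambda$, and independent of $\lambda$.

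Now $\det(H_1+H_2)=2\lambda(1-\lambda)(1+c_1)$ is positive at $\lambda=1$ and for large $\lambda$. So $H_1+H_2$ is positive definite near $1$ by (2.3), and negative definite for large $\lambda$ by §2.2. The vectors $\pm(1,1,0)$ have medians of opposite signs, a contradiction. ∎

## 6. Construction of triunduloids

Fix $(s,t)\in(1,\infty)\times\mathbf T$. By Corollary 3.3 there are unique $\tau_j$ with $\alpha_j(s)^2=\pi^2(1-2t_j)^2$. Then $\Pi(s)=0$, so Proposition 5.1 applies.

### 6.1. A hypergeometric equation

Let $\Sigma$ be the disk $|x|\le1$ minus the cube roots of unity $q_j$, and put $p_j=1/(x-q_j)$. For $\{i,j,l\}=\{1,2,3\}$ put $\mu_{ij}=\frac12(\mu_i+\mu_j-\mu_l)$. For $\lambda\notin[0,1]$, let $\mathcal V^0(\lambda)$ be the solution space of
$$\varphi''+P\varphi=0,\qquad P=\sum_{i<j}\mu_{ij}(p_i-p_j)^2. \tag{6.1}$$
The exponents at $q_j$ are $\frac12\pm\alpha_j/2\pi$. Define $P^\natural=\sum\mu_{ij}|p_i-p_j|^2$, and pair $\mathcal V^0(\bar\lambda)$ with $\mathcal V^0(\lambda)$ by
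$$J_x(\tilde\varphi,\varphi)=\overline{(\tilde\varphi-x\tilde\varphi')}(\varphi-x\varphi')-\overline{\tilde\varphi'}\varphi'-(1-|x|^2)P^\natural\,\overline{\tilde\varphi}\,\varphi .$$
This pairing is Möbius invariant if $\varphi$ transforms as a $(-\frac12)$-differential. We need three facts.

**(i)** In an upper half-plane coordinate, $J_x$ equals $i(\overline{\tilde\varphi}\varphi'-\overline{\tilde\varphi'}\varphi)$ on the boundary. So it is a constant $J_j$ on the $j$-th arc. By reflection, $J_j^{-1}J_{j+1}$ is the local monodromy at $q_j$, with half-trace $c_j$.

If $\lambda>1$ and $\alpha_j=2\pi i\sigma$ with $\sigma\ne0$ real, then $J_j+J_{j+1}$ is negative definite. Indeed, it is definite because $c_j<-1$, and it equals $-2\sigma(1-e^{-2\pi\sigma})$ on the solution with exponent $\frac12+i\sigma$.

**(ii)** As $\lambda\to\infty$, the quadratic form $\lambda^{-1}\sum\mu_{ij}(x_i-x_j)^2$ tends to $\pi^{-2}|\sum x_j\mathbf W_j|^2$. Here the $\mathbf W_j$ are the side vectors of a triangle with side lengths $W_j$. Hence $\lim P^\natural/\lambda\geq0$. Also, $Q=\lim P\,dx^2/\lambda$ is positive along $\partial\Sigma$, and so it has one simple zero inside.

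**(iii)** We have $\mu_{ij}(s)=t_it_j$, so $\varphi_s=\prod(x-q_j)^{t_j}$ belongs to $\mathcal V^0(s)$. Moreover $J_x(\varphi_s,\varphi_s)=0$ for *every* $x\in\Sigma$. To see this, note that $V\mapsto|1-xV|^2-|V|^2$ vanishes at each $p_j$. Its value at $\varphi_s'/\varphi_s=\sum t_jp_j$ is therefore $(1-|x|^2)\sum t_it_j|p_i-p_j|^2$.

### 6.2. Crossing the cut

Let $0<\lambda<1$ and $\delta_j=d_j(\lambda)/2\pi$. By the triangle inequalities, there is an automorphism $m=m(x)$ of the disk after which $\sum\delta_jq_j=0$. It can be chosen analytic in $\lambda$, with limits at $0$ and $1$. In this subsection we use $m$ as coordinate and keep the names $q_j,p_j$. Put
$$D=\sum\delta_j,\quad\Lambda=1+iD,\quad r=\sum\delta_j\bar q_jp_j,\quad\rho=\sum\delta_jp_j=mr,\quad r^*=\sum\delta_jq_jp_j=m\rho-D .$$
Consider the Fuchsian system
$$\xi'=ir^*\eta,\qquad\eta'=ir\xi, \tag{6.2}$$
whose exponents are $\pm i\delta_j$. Put $\varphi_\pm=\xi\mp m\eta$.

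**Lemma 6.1.** *The maps $(\xi,\eta)\mapsto\varphi_\pm$ are isomorphisms onto $\mathcal V^0(\lambda\pm i0)$. They multiply Wronskians by $-\Lambda$ and $\bar\Lambda$, respectively. For a non-zero solution, $J_m(\varphi_-,\varphi_+)/\Lambda$ equals $|\xi|^2+|\eta|^2$ if $|m|=1$, and has positive imaginary part if $|m|<1$.*

*Proof.* We compute $\varphi_+'=-i\rho\varphi_+-\Lambda\eta$ and $\varphi_-'=i\rho\varphi_-+\bar\Lambda\eta$, which gives the Wronskians. Differentiating again,
$$\varphi_+''=-(i\rho'+\rho^2+i\Lambda r)\varphi_+ .$$
On the upper edge, $\mu_j=\delta_j^2-i\delta_j$. Hence
$$\sum_{i<j}\mu_{ij}(x_i-x_j)^2=\Big(1-\frac iD\Big)\sum\delta_j\bar q_jx_j\sum\delta_jq_jx_j-i\sum\delta_jx_j^2+\frac iD\Big(\sum\delta_jx_j\Big)^2, \tag{6.3}$$
because both sides depend only on the differences and have the same diagonal coefficients. Taking $x_j=p_j$ and using $rr^*=\rho^2-Dr$ gives $P=i\rho'+\rho^2+i\Lambda r$. The case of $\varphi_-$ follows by changing the signs of $i$ and $\eta$.

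Now put
$$U=1-|m|^2,\qquad S=U\sum\delta_j|p_j|^2=D-2\,\mathrm{Re}(m\rho),\qquad R=\frac{U^2|r|^2+DS}{2D}.$$
Then $\frac12(|r|^2+|r^*|^2)=|\rho|^2+DR$, and polarizing (6.3) gives $UP^\natural=U|\rho|^2-iS-i\Lambda UR$. With $\hat\xi=\xi+iDm\eta$, we have $\varphi_\pm-m\varphi_\pm'=\hat\xi\pm im\rho\varphi_\pm$. Substitution yields
$$J_m(\varphi_-,\varphi_+)=|\hat\xi|^2+\Lambda^2|\eta|^2+iD\varphi_+\bar\varphi_-+i\Lambda U\big(R\varphi_+\bar\varphi_-+\rho\varphi_+\bar\eta-\bar\rho\eta\bar\varphi_-\big).$$
The first three terms add up to $\Lambda(|\xi|^2+|\eta|^2+iDU|\eta|^2)$. This settles the case $U=0$. In general it gives
$$\mathrm{Im}\,\frac{J_m(\varphi_-,\varphi_+)}\Lambda=U\Big(R|\xi|^2+(S-R|m|^2)|\eta|^2\Big).$$
By Cauchy–Schwarz, $U|r|^2\le DS$. So $0<R\le S$ when $|m|<1$, and the right side is positive. ∎

### 6.3. A vector bundle over the $\lambda$-plane

We modify $\mathcal V^0$ in two ways. At $s$, we keep only the local sections with $\varphi(s)\in\mathbb C\varphi_s$. Along $(0,1)$, we identify $\varphi_+/\sqrt\Lambda$ on the upper edge with $-i\varphi_-/\sqrt{\bar\Lambda}$ on the lower edge. This defines a holomorphic bundle $\mathcal V$ over $\mathbb C\setminus\{0,1\}$. Equip it with
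$$\mathrm{vol}=\frac\lambda{\lambda-s}\,\mathrm{Wronskian},\qquad H_j=\varpi J_j,\qquad\varpi=\frac{\lambda\sqrt{\lambda(\lambda-1)}}{\lambda-s}\sim\lambda\ \text{ at }\infty.$$
These objects are holomorphic at $s$ by (iii), and across $(0,1)$ by Lemma 6.1. On $(0,1)$ we get $H_j=|\varpi|(|\xi|^2+|\eta|^2)$, evaluated on the $j$-th arc. Thus (2.3) holds.

We will use the following fact twice. Two triples of $2\times2$ matrices with the same invertible Gram matrix are related by a unique element of $SO(4,\mathbb C)$. This element has the form $H\mapsto g_1Hg$, with $g_1,g\in SL_2$ unique up to a common sign. The matrices $g_1,g$ are polynomially bounded in terms of the two triples and the inverse Gram determinant.

**Lemma 6.2.** *The data $\mathcal V,\mathrm{vol},H_j$ extend over $0$ and $1$, with $H_j-H_1=O(\lambda^2)$. The Cauchy data $(\varphi(x),\varphi'(x))$ of a holomorphic section grow at most polynomially at these two points.*

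*Proof.* We first choose local models with the right Gram matrix.

Near $1$, the Gram matrix is holomorphic. At $1$ it has zero diagonal and positive off-diagonal entries. So it is realized by holomorphic real symmetric matrices that are positive definite for $\lambda<1$.

Near $0$, put $Y_j=(H_j-H_1)/\lambda^2$ for $j=2,3$. Their Gram matrix is holomorphic, and is negative definite at $0$ by the triangle inequalities for the $|F_j|$. Realize them by off-diagonal matrices. Since $\langle H_1,Y_j\rangle=O(\lambda^2)$, we can realize $H_1$ by
$$\begin{pmatrix}\lambda(1-\lambda)+oo^\dagger&o\\o^\dagger&1\end{pmatrix},\qquad o=O(\lambda^2).$$

On the part of $(0,1)$ near either point, there is $g\in SL_2$ such that the matrices $g^\dagger H_jg$ are the model. Continue $g$ to a small disk slit along the opposite real radius. Its two boundary values agree up to a sign, and we must make this sign $+$.

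To the right of $1$, the form $H_1+H_2$ is positive definite, by (i) and $\varpi<0$. So is its model. Hence the sign at $1$ is $+$.

If the sign at $0$ is $-$, multiply $g$ by $\mathrm{diag}(\lambda^{-1/2},\lambda^{1/2})$. The new model is still holomorphic, and its differences are unchanged.

In both cases $g$ defines the extension. The coefficients of (6.1) are $O(\log^2|1-\lambda|)$ near $1$ and bounded near $0$. So the $J_j$, and hence $g$, grow at most polynomially. ∎

All the forms $H_j(0)$ have the same kernel $\mathbb C\psi_0$. We scale $\psi_0$ so that $H_j(0)=|\mathrm{vol}(\psi_0,\cdot)|^2$.

### 6.4. The vanishing lemma

**Lemma 6.3.** *Let $x\in\Sigma$, and let $\psi$ be an entire section of $\mathcal V$ with $\varphi(x)=O(1/\lambda)$ at infinity. Assume that either*

(a) *$\varphi'(x)=O(1/\lambda)$, or*

(b) *$\varphi'(x)=O(1)$ and $\psi(0)\in\mathbb C\psi_0$.*

*Then $\psi\equiv0$.*

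*Proof.* Put $\mathcal F(\lambda)=\varpi J_x(\varphi(\bar\lambda),\varphi(\lambda))$.

If $|x|=1$, then $\mathcal F=H_j(\psi,\psi)$ is entire and bounded, and it vanishes at $\infty$ or at $0$. So $\mathcal F\equiv0$, and positivity on $(0,1)$ gives $\psi\equiv0$.

Let $|x|<1$ and suppose that $\psi\not\equiv0$. By (iii), $\mathcal F$ is holomorphic off $[0,1]$. On the upper edge it equals $|\varpi|J_m(\varphi_-,\varphi_+)/\Lambda$, so there $\mathrm{Im}\,\mathcal F>0$ almost everywhere.

Solutions of (6.2) are bounded on the disk. The maximum principle therefore gives $|\varpi|(|\xi|^2+|\eta|^2)\le\max_jH_j(\psi,\psi)$. Hence, on both edges,
$$|\mathcal F|\le C(1+D)\max_jH_j(\psi,\psi).$$
By Lemma 6.2 and Phragmén–Lindelöf, $\mathcal F$ is $O(|1-\lambda|^{-1/2})$ near $1$ and bounded near $0$. In case (b) it is $O(\lambda)$ near $0$. Cauchy's formula now gives
$$\mathcal F(\lambda)=C_1\lambda+C_0+\frac1\pi\int_0^1\frac{\mathrm{Im}\,\mathcal F(\sigma+i0)}{\sigma-\lambda}\,d\sigma .$$
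In case (a), $C_1=0$, and $C_0\le0$ by (ii). In case (b), $C_1=-(1-|x|^2)\lim|\varphi'(x)|^2\le0$, and $C_0\le0$ because $\mathcal F(0)=0$. In both cases $\mathcal F<0$ on $(1,\infty)$.

On the other hand, as $\lambda\downarrow1$ the three functions $\mu_j$ tend to $+\infty$ and are asymptotically equal. So $P^\natural\to+\infty$, and $J_x$ becomes negative definite. Since $\varpi<0$ there, we get $\mathcal F\ge0$, a contradiction. ∎

### 6.5. The solution

For $x\in\Sigma$, extend $\mathcal V$ to $\lambda=\infty$ by using $(\varphi(x),\varphi'(x))$ as holomorphic fibre coordinates. The extension has degree zero, because $\mathrm{vol}$ has no zeros or poles. By Lemma 6.3(a), it is trivial.

By Lemma 6.3(b), it has a unique global unimodular frame $\psi_1,\psi_2$ such that $\psi_1(0)=\psi_0$ and the coordinate $\varphi(x)$ of $\psi_2$ vanishes at infinity. This is a normalized Birkhoff factorization, so it depends holomorphically on $x$ [PS].

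Write $\psi=a\psi_1+b\psi_2$. Then $\binom ab=T\binom\varphi{\varphi'}$, where $T(x,\lambda)$ is holomorphic near $\lambda=\infty$ and $T(x,\infty)$ is lower triangular. The vector $\binom ab$ solves a linear system in $x$ with the traceless matrix
$$T\begin{pmatrix}0&1\\-P&0\end{pmatrix}T^{-1}+T'T^{-1}.$$
This matrix is entire in $\lambda$. At infinity its lower left entry grows linearly and the other entries are bounded. At $\lambda=0$ it annihilates $\binom10$. Hence it has the form (2.1), with
$$dz=T_{11}(x,\infty)^2\,dx\neq0,\qquad dz\,df=Q .$$

On the $j$-th arc, consider the matrix of $H_j$ in the frame $\psi_1,\psi_2$. It is entire and $O(\lambda)$, and its lower right entry is bounded. It equals $\mathrm{diag}(0,1)$ at $0$ and has determinant $\lambda(1-\lambda)$. Its upper right entry is asymptotic to $-\lambda\nu$, where $\nu=xz'/|z'|$ is the exterior normal. So it is the matrix $K$ of (2.1), and (2.2) gives $d\nu=dz-d\bar f$.

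Put $N=z-\bar f$ and $du=-\mathrm{Re}(\bar N dz)$. Choose the constants so that $N=\nu$ and $u=0$ on the first arc. By (2.4), the form defined by $E$ is congruent to $H_1$ modulo $\lambda^2$ at every point. Since $H_j\equiv H_1$ modulo $\lambda^2$, we obtain $N=\nu$ and $u=0$ on all three arcs. Also $\Delta u=-2$. It remains to study the ends and the sign of $u$.

### 6.6. The ends

**Proposition 6.4.** *The $j$-th end converges exponentially to $\Omega_{\tau_j}$.*

*Proof.* We drop the index $j$. Put $\zeta=(q-x)/(q+x)=e^{-\pi w/W}$, and regard $\varphi$ as a $(-\frac12)$-differential in $w$. Choose a contour $\mathcal C$ around $[0,s]$ that is symmetric about $\mathbb R$, avoids $\lambda_+$, and leaves every $\lambda_m$ outside.

*The model.* There are no resonances near $\mathcal C$. So Frobenius' method gives a gauge transformation $B=I+O(\zeta)$ that takes Cauchy data of
$$\varphi_{ww}=(\alpha/2W)^2\varphi$$
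to Cauchy data of (6.1). It is unimodular and real on both sides of the strip, so it preserves the two boundary forms.

Use $B$ to glue $\mathcal V$ inside $\mathcal C$ to the solution space of this model outside. The boundary case of Lemma 6.3 still applies. Thus §6.5 produces a matrix $T_0$ and a function $v_0=dz_0/dw$, meromorphic on $\mathbb C$. On both lines $\mathrm{Im}\,w=\pm W/2$ they are regular and (2.6) holds.

*The model is a band.* The endomorphism (3.5) is holomorphic inside $\mathcal C$. Outside, it is $2Wy/\alpha=\lambda+O(1)$ times the matrix of the model equation. In the frame $\psi_1,\psi_2$ it is therefore a polynomial,
$$X=\begin{pmatrix}\lambda h&\lambda v_0-\kappa_1\\\lambda(\kappa_2-\lambda/v_0)&-\lambda h\end{pmatrix}.$$
From $dX=[A,X]$, the $\kappa_i$ are constant and $h=-v_0'/2v_0$. From $X^2=y^2I$ we get $\kappa_1\kappa_2=\kappa^2$. From $KX+X^\dagger K=0$ we get $\kappa_2=\bar\kappa_1$. After a rotation of $z_0$, we have $\kappa_1=\kappa_2=\kappa$, and $v_0$ solves (3.1).

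If $\tau<1$, then $v_0=v_\tau(\cdot+w_0)$ for some $w_0\in\mathbb C$. Put $\sigma=\mathrm{Im}\,w_0$. Comparing (2.6) with (3.2) gives $\beta(\sigma\pm W/2)=\pm2$. Modulo $2L$, the first condition says $\sigma\in\{0,L-W\}$ and the second says $\sigma\in\{0,W-L\}$. Since $0<W<L$, we get $\sigma\equiv0$, and $w_0$ can be taken real.

If $\tau=1$, the non-constant solutions of (3.1) are $-\tan^2\sqrt\kappa(w+w_0)$. They satisfy the first equation in (3.2) with $\beta$ a translate of $-2\sqrt\kappa\tanh(2\sqrt\kappa\,\cdot)$. This function is decreasing, which contradicts (2.6). So $v_0\equiv1$.

*The error.* The matrix $T_0$ sends the model solutions $e^{\pm\alpha w/2W}$ to the Floquet solutions with $X=\pm y$. So on $\mathcal C$,
$$|T_0|^2\le Ce^{|\Theta|\,\mathrm{Re}\,w/W},\qquad\Theta=\mathrm{Re}\,\alpha-2W\ell .$$
The function $\Theta$ is bounded, and harmonic off $[0,\lambda_-]\cup[\lambda_+,\infty)$. Its boundary values are $\pi$ on $[0,1)$ and $0$ beyond $1$. Hence $0\le\Theta<\pi$ on $\mathcal C$, and $T_0BT_0^{-1}-I$ is exponentially small.

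Now $TT_0^{-1}$ is the outer factor in the normalized Birkhoff factorization of the loop $T_0BT_0^{-1}$. So it is exponentially close to $I$, and
$$dz/dz_0=(TT_0^{-1})_{11}(\infty)^2=1+O(e^{-\epsilon\,\mathrm{Re}\,w}).$$
Finally, $\int\sqrt Q$ differs from $w$ by a constant plus $O(\zeta)$. ∎

The superharmonic function $u$ vanishes on $\partial\Sigma$ and has non-negative lower limit at the ends. Hence $u>0$. We have constructed a triunduloid $\Omega(s,t)$.

## 7. Uniqueness

### 7.1. An index inequality

Consider a triunduloid, and let $\lambda\notin[0,\infty)$. By Levinson's theorem, the solutions of (2.1) that decay along the $j$-th end form a line $\mathcal D_j(\lambda)$. This line depends continuously on $\lambda$, and $M_j$ acts on it by $-e^{-i\alpha_j}$. All other solutions are asymptotic to growing Floquet solutions.

**Lemma 7.1.** *Suppose that non-zero $\psi\in\mathcal V(\lambda)$ and $\tilde\psi\in\mathcal V(\bar\lambda)$ satisfy $H_j(\tilde\psi,\psi)=0$ for all $j$. Put $\varepsilon_j=-1$ if $\psi\in\mathcal D_j$, and $\varepsilon_j=1$ otherwise. Then $M_j\psi=-e^{i\varepsilon_j\alpha_j}\psi$ and*
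$$\sum\varepsilon_j(\mathrm{Re}\,\alpha_j-\pi)\ge0 .$$

*Proof.* On the $j$-th boundary curve, the hypothesis says that
$$(\overline{\tilde a},\overline{\tilde b})=\sigma_j\big(b-\lambda\bar\nu a,\ -\lambda(a-\nu b)\big).$$
By (2.2), $\sigma_j\ne0$ is constant. It follows that $M_j\psi=(\sigma_j/\sigma_{j+1})\psi$, which gives the first claim. It also follows that $\tilde\psi$ decays along an end exactly when $\psi$ does.

The holomorphic function $\mathcal B=k\,\tilde ab+(k^2/\bar k)\,a\tilde b$ has boundary values
$$\mathcal B/\bar\sigma_j=k\big(|b|^2+|\lambda||a|^2\big)+2i|\lambda|\,\mathrm{Im}(\bar k\nu\bar ab). \tag{7.1}$$
These lie in the open right half-plane.

Take an upward cross-cut of the $j$-th end. Let $\chi_j$ be the change of $\arg\mathcal B$ along it, minus the principal argument of (7.1) at the top, plus that at the bottom. Then $\chi_j\equiv\arg(\sigma_j/\sigma_{j+1})$ modulo $2\pi$. By the argument principle, $\sum\chi_j\ge0$. It suffices to show that $\chi=\varepsilon(\mathrm{Re}\,\alpha-\pi)$ for Floquet solutions on a band, since we can send the cuts to infinity.

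On a band, $\chi$ has the same value on two cuts one period apart. So $\mathcal B$ has no zeros, and $\chi$ is continuous in $\lambda\in\mathbb C\setminus[0,\infty)$. The desired identity holds modulo $2\pi$, so we need only check it as $\lambda\to-\infty$.

There we may take $\tilde\psi=\psi$ and $\mathcal B=2kab$. By (2.7), the change of argument is $2\varepsilon kW+o(1)$. The argument of (7.1) tends to $\varepsilon\pi/2$ at the top and to $-\varepsilon\pi/2$ at the bottom. Thus $\chi=\varepsilon(2kW-\pi)+o(1)$, as required. ∎

### 7.2. Comparing two triunduloids

Take two triunduloids with the same $\tau_j$. Both are defined on $\Sigma$. They have the same $Q$, because $Q$ extends to the sphere with three double poles whose leading coefficients are $W_j^2/\pi^2$. By Proposition 5.2, Proposition 5.1 applies.

Since $\Gamma\not\equiv0$, the two triples $(M_j)$ are absolutely irreducible over the field of meromorphic functions. They have equal traces, so they are conjugate by a matrix $g(\lambda)$, unique up to a scalar. Take $g$ entire and nowhere zero. By Schur's lemma, there is a scalar $r(\lambda)$ with
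$$g^\dagger H_j^{(2)}g=rH_j^{(1)},\qquad r^2=\det g\,\det g^\dagger. \tag{7.2}$$
Let $\iota(\lambda)$ be the order of vanishing of $\det g$ at $\lambda$. Its parity is additive under composition of such comparisons.

**Lemma 7.2.** *We have $\iota=0$ outside $\{0,s_-,s_+\}$. Moreover $\iota(0)\le1$ and $\iota(s_\pm)\le\operatorname{ord}_{s_\pm}\Gamma$.*

*Proof.* Let $\lambda_0\geq0$. The Gram determinant of $H_1$, $(H_2-H_1)/\lambda^2$, $(H_3-H_1)/\lambda^2$ is $(1-\lambda)^3\Gamma/\lambda^5$. By Proposition 5.1, its only zeros on $[0,\infty)$ are $s_\pm$ and a simple zero at $0$.

In suitable local frames, $g=\mathrm{diag}(1,(\lambda-\lambda_0)^\iota)$. By (7.2), the upper left entries of these three matrices for the second triunduloid vanish to order $\iota$. So their Gram determinant vanishes to order at least $\iota$. This proves the claims on $[0,\infty)$.

Now suppose that $\iota(\lambda_0)>0$ for some $\lambda_0\notin[0,\infty)$. By (7.2), both $g(\lambda_0)$ and $g(\bar\lambda_0)$ have rank one. Their kernels satisfy the hypothesis of Lemma 7.1 for the first triunduloid, and their images satisfy it for the second. Let $\varepsilon_j,\varepsilon_j'$ be the resulting signs. The eigenvalues of $M_j$ on $\ker g(\lambda_0)$ and on $\operatorname{im}g(\lambda_0)$ are reciprocal.

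The map $g$ sends $\mathcal D_j^{(1)}$ into $\mathcal D_j^{(2)}$ for generic $\lambda$, and hence for all $\lambda$. So $\varepsilon_j$ and $\varepsilon_j'$ are not both $1$. If both are $-1$, then $\alpha_j\in\pi\mathbb Z$, and $\alpha_j\ge2\pi$ by Proposition 3.1(d). Adding the two inequalities of Lemma 7.1 excludes this.

Thus $\varepsilon'=-\varepsilon$, and $\sum\varepsilon_j(\alpha_j-\pi)$ has zero real part. It also lies in $2\pi\mathbb Z$, because $M_1M_2M_3=I$. So it vanishes. For equal signs this contradicts Proposition 3.1(d). For unequal signs it gives $\Pi(\lambda_0)=0$, contrary to Proposition 5.1. ∎

**Lemma 7.3.** *The sum of $\iota$ over the set $\{s_-,s_+\}$ is even. If it is zero, the two triunduloids coincide.*

*Proof.* Scale $g$ so that $\det g$ is a monic real polynomial, of degree $n$. Then $r=\pm\det g$. Let $G(x,\lambda)$ be the matrix of $g$ acting on values at $x$. Then
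$$dG=A^{(2)}G-GA^{(1)}\ \text{ on }\Sigma,\qquad G^\dagger K^{(2)}G=rK^{(1)}\ \text{ on }\partial\Sigma. \tag{7.3}$$
Put $\hat G=\mathrm{diag}(1,1/k)\,G\,\mathrm{diag}(1,k)$. Cut the ends far out to obtain a compact set $\Sigma_0$. Let $\lambda\to\infty$ on good circles, and let $\mathcal N$ be the larger of the suprema of $|\hat G(\cdot,\lambda)|$ and $|\hat G(\cdot,\bar\lambda)|$ on $\Sigma_0$.

The boundary relation continues $\hat G$ holomorphically a fixed distance across the free boundary, with a bound $C\mathcal N$. On the ends, use the gauge (2.7). By (2.8) and $GM^{(1)}=M^{(2)}G$, the off-diagonal entries are $O(\mathcal N/k)$. By (7.3), so are the derivatives of the diagonal entries.

Hence $\hat G/\mathcal N$ subconverges uniformly on $\Sigma_0$ to a non-zero holomorphic limit, which is constant and diagonal in the gauge (2.7). Continuation around the zero of $Q$ exchanges the two diagonal entries, so they are equal. The limit is therefore a non-zero multiple of $\mathrm{diag}(\rho,1/\rho)$, where $\rho^2=dz^{(2)}/dz^{(1)}$.

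Taking determinants gives $\mathcal N\asymp|\lambda|^{n/2}$. So $G$ is a polynomial in $\lambda$, and $G_{11}$ has degree exactly $n/2$. Thus $n$ is even, and the leading coefficient of $G$ is $\pm\begin{pmatrix}\rho&0\\ *&1/\rho\end{pmatrix}$.

Since $\nu^{(2)}/\nu^{(1)}=\rho/\bar\rho$, the upper right entry of the boundary relation gives $r=+\det g$. By (2.3), $r>0$ on $(0,1)$. So $r$ has an even number of zeros in $(1,\infty)$, which is the first claim.

If it has none, then $n=\iota(0)\le1$, so $n=0$ and $G$ is independent of $\lambda$. The boundary relation at $\lambda=0$ gives $G_{21}=0$ and $|\rho|=1$. By (7.3), $\rho$ is constant. ∎

## 8. Embeddedness

**Proposition 8.1.** *For $t=(\frac13,\frac13,\frac13)$ and $s$ near $1$, the map $z$ is injective.*

*Proof.* We argue along a sequence $s\to1$. Since $s\ge\lambda_->1$, we have $\tau\to0$. So $\mu=O(\tau^2)$ on the annulus $\mathcal A=\{\frac32\le|\lambda|\le3\}$, and we may take $\mathcal C=\{|\lambda|=2\}$ in §6.6.

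*The core.* The function $\mathsf b=2(1-\lambda)(c-1)/\lambda^3$ has no zeros in $|\lambda|\le3$, and $|\mathsf b|\asymp|\mu|^2$ on $\mathcal A$. The matrices $Y_j=(H_j-H_1)/(\lambda^2\sqrt{\mathsf b})$, $j=2,3$, have a constant negative definite Gram matrix, and $\langle H_1,Y_j\rangle\to0$.

Choose a unimodular frame over $|\lambda|\le3$ in which $Y_2,Y_3$ are fixed off-diagonal matrices. The off-diagonal entries of $H_1$ then tend to zero, and the product of its diagonal entries tends to $\lambda(1-\lambda)$. A real diagonal change of frame makes $\pm(H_1)_{11}$ a monic polynomial with its zeros in this disk. Then $H_1$ is bounded.

On $\mathcal A$, the three matrices are also bounded in the frame of Cauchy data at $x=0$, since there $J_j=\mathrm{diag}(1,-1)+O(\mu)$. By the fact in §6.3, the transition matrices are bounded, so they subconverge.

The limit factorization problem is solvable for $|x|=1$, by the boundary case of Lemma 6.3. It is solvable inside by Hurwitz's theorem, because solvability fails exactly at the zeros of a holomorphic determinant [PS]. So $T$ and $z$ converge on compact subsets of $\Sigma$. The limit has $df=0$, and after a translation it is a conformal map $z_\infty$ onto the unit disk.

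*The ends.* In the coordinate $\zeta$, the potential is even and equals $\mu(\zeta^{-2}+O(1))$. So $B=I+O(\tau^2\zeta^2)$ for $|\zeta|\le1$, and $T_0$ has the same limit as $T$ on the arc $|\zeta|=1$. Here Cauchy data are taken with respect to $\log\zeta$.

Over one period of a side of the band, $\int|df_0|=\int|dz_0|$. By the divergence theorem this equals the area of a period cell, so it is bounded. The period divided by $W$ tends to infinity. By Gronwall's lemma, solutions of (2.1) for the band therefore grow at most like $C|\zeta|^{-o(1)}$ along the sides. Hence $|T_0|\le C|\zeta|^{-3/4}$ there.

It follows that $T_0BT_0^{-1}=I+O(\tau^2)$ on the boundary of the half-strip $|\zeta|\le1$. By the maximum principle,
$$dz/dz_0=1+O(\tau^2)\quad\text{on the whole half-strip.} \tag{8.1}$$

Write $v_\tau=e^{\omega+i\vartheta}$. On the sides, the skewness of $X$ and (2.6) give $(\mathrm{Re}\,h)^2=\kappa^2\sin^2\vartheta$ and $(\mathrm{Im}\,h)^2=\sinh^2\omega$. The real part of the second equation in (3.1) becomes
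$$(\kappa\cos\vartheta-\cosh\omega)^2=(\lambda_--1)(\lambda_+-1)>0.$$
By continuity from $\tau=1$ and the maximum principle, $|\vartheta|\le\arccos(1/\kappa)$ on the strip. Since $1/\kappa\sim\tau$, (8.1) shows that $dz/dw$ takes values in an open half-plane through the origin. The half-strip is convex, so $z$ is injective on it.

*Conclusion.* The three fluxes have equal length and sum zero, so the ends make angles $2\pi/3$. By (8.1), the points with $\zeta\to0$ are mapped within $o(1+|z|)$ of the chain of unit disks centred at $2z_\infty(q_j),4z_\infty(q_j),\dots$. These three chains are disjoint and diverge linearly. Each meets the closed unit disk only at $z_\infty(q_j)$.

So two points with the same image must eventually lie in one half-strip, or in a fixed compact part of $\Sigma$. In both cases they coincide. ∎

## 9. Proof of Theorem 1.4

Section 6 defines $\Omega(s,t)$ and proves item 1. Proposition 8.1 is item 3.

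Fix $(\tau_1,\tau_2,\tau_3)$. At a zero $s>1$ of $\Gamma$, we have $\sum\pm\alpha_j(s)=\pi$ for some choice of signs. By Proposition 3.1(c), the three summands are real, lie in $(-\pi,\pi)$, and are uniquely determined. Write them as $\pi(1-2t_j)$. This shows that the parameters $(s,t)$ giving these three bands correspond bijectively to the points of the set $\{s_-,s_+\}$. So item 2 will follow from Section 5 once bijectivity is proved.

We claim that, at such a point $s$, the line $\mathbb C\varphi_s$ is the only line that is null for all three $J_j$. Any other line is spanned by $\varphi_s(Z-Z_0)$, where $Z=\int\varphi_s^{-2}dx$ is a Schwarz–Christoffel map. This solution is null for $J_j$ exactly when $Z_0$ lies on the straight line containing the image of the $j$-th arc. At least two of the $t_j$ are less than $\frac12$. So the image has two distinct finite vertices with angles in $(0,\pi)$, and the three straight lines are not concurrent. This proves the claim.

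Now let $\Omega$ be any triunduloid with these ends. By Proposition 5.2, the points $s_\pm$ exist. Near them, compare the bundle of $\Omega$ with $(\mathcal V^0,J_j)$ as in §7.2. Let $\iota^0$ be the sum of the resulting orders over the set $\{s_-,s_+\}$. The Gram argument of Lemma 7.2 gives $\iota^0\le2$.

For a constructed triunduloid, $\iota^0=1$. By Lemma 7.3 and the additivity of parity, $\iota^0$ is odd for $\Omega$ as well. Thus $\iota^0=1$.

So there is exactly one $s\in\{s_-,s_+\}$ at which the bundle of $\Omega$ differs from $\mathcal V^0$. Near $s$, it consists of the sections of $\mathcal V^0$ whose value at $s$ lies in a fixed line. By (7.2) this line is null for every $J_j$, so it is $\mathbb C\varphi_s$. Hence the comparison of $\Omega$ with $\Omega(s,t)$ has $\iota(s_\pm)=0$, and Lemma 7.3 gives $\Omega=\Omega(s,t)$.

This proves surjectivity. The argument recovers the $\tau_j$, $s$ and $t$ from $\Omega$, which proves injectivity. ∎

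*Proof of the corollaries.* A Serrin domain contains no disk of radius greater than one. So if its boundary is compact, it is bounded, and is a disk by [Se]. Otherwise, if it has at most three boundary components, Theorem 1.1 shows that it is a band or is bounded by three proper arcs. In the latter case it is a triunduloid, by Theorem 1.2. This proves Corollary 1.5.

Item 1 gives $n_j\le2\pi t_j$, so $\sum n_j\le2\pi$. For three equal ends, $\Gamma$ vanishes in $(1,\infty)$ exactly where $\alpha=\pi/3$. This value is attained if and only if $n\le2\pi/3$. This proves Corollary 1.6. ∎

## 10. Final discussion and open problems

Every $\Omega(s,t)$ has embedded ends, but we have proved global embeddedness only in the range of Theorem 1.4(3). The exact set of embedded parameters remains to be determined.

For $k\ge4$ ends, the classification of coplanar CMC surfaces [GKS2] suggests that the simply connected immersed solutions form a cell of dimension $2k-3$. Theorem 1.2 and Lemma 7.1 do not depend on the number of ends. However, the functions $c_j$ no longer determine the forms $H_j$, and (6.1) acquires accessory parameters. A new argument is needed for this case, and also for three-ended domains with holes.
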